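\documentclass[12pt]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}

\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathbf g}

\begin{document}

\title[Coverings by finite cyclic subgroups]{Coverings of commutators by finite cyclic subgroups in compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E18; 20F14; 20F50; 20D10.}
\keywords{Profinite groups; multilinear commutators; Burnside problems; Fitting height}

\begin{abstract}
Let $w$ be a multilinear commutator word. We prove that if the $w$-values of a compact group are covered by finite cyclic subgroups, however many, then the abstract subgroup they generate is locally finite. For $w=x$ this is Zelmanov's theorem on periodic compact groups. We deduce that, for every $n$, a residually finite group satisfying the law $w^n=1$ has locally finite verbal subgroup $w(G)$, and that the groups with $w^n=1$ and $w(G)$ locally finite form a variety. The proofs rest on a covering theorem for arbitrary words in finite soluble groups.
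\end{abstract}

\maketitle

\section{Introduction}

When the values of a word in a group lie in a union of subgroups of a prescribed kind, the subgroup generated by those values often resembles the subgroups of the covering. Fern\'andez-Alcober, Morigi and Shumyatsky \cite{FMS} showed that if the commutators of a profinite group lie in $m$ procyclic subgroups, then its closed derived subgroup is an extension of a finite group, of order bounded in terms of $m$, by a procyclic group. Many results of this type are now known for countable coverings; see the survey \cite{AS}. For instance, if the values of a multilinear commutator in a profinite group are covered by countably many periodic closed subgroups, then they generate a locally finite closed subgroup \cite{DMS}.

A \emph{multilinear commutator} is a word built by nesting commutators in distinct variables. Examples are the lower central words $\gamma_k$ and the derived words, defined by $\delta_0=x$ and $\delta_{k+1}=[\delta_k,\delta_k]$ with disjoint sets of variables. Throughout the paper $w(G)$ is the \emph{abstract} subgroup generated by the $w$-values, even if $G$ has a topology. Compact groups are Hausdorff.

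Here we place no restriction on the number of covering subgroups, and ask instead that they be finite. That is, we assume only that every $w$-value has finite order. For $w=x$ this is the Burnside problem for compact groups, which Zelmanov \cite{Z1} solved after Wilson \cite{W} had reduced it to pro-$p$ groups. It has been conjectured that periodic word values in a profinite group always generate a locally finite subgroup (see \cite[Section 1]{KS2} and \cite[Section 4]{AS}). Khukhro and Shumyatsky \cite{KS2} proved this for multilinear commutators under the stronger hypothesis that all closed pronilpotent subgroups generated by $w$-values are periodic. Our main result needs no hypothesis on products of $w$-values.

\begin{thmA}
Let $w$ be a multilinear commutator and let $G$ be a compact group in which every $w$-value has finite order. Then $w(G)$ is locally finite.
\end{thmA}

The conjecture and the theorem in \cite{KS2} concern the closure of $w(G)$. In a finitely generated profinite group the abstract subgroups $\gamma_k(G)$ are closed, by a theorem of Nikolov and Segal \cite{NS}. So Theorem A proves the conjecture as stated for finitely generated profinite groups and the words $\gamma_k$, and in particular for ordinary commutators. We do not know whether the closure of $w(G)$ is periodic in general.

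Theorem A also has consequences for abstract groups. Problems 15.104 and 17.126 of the Kourovka Notebook \cite{Kou} ask whether $w(G)$ is locally finite when $G$ is residually finite and satisfies a law $w^n=1$; the second concerns $w=[x,y]$. For multilinear commutators Shumyatsky proved this when $n$ is a prime power \cite{S1,S2}. For general $n$ he proved it when all products of at most $896$ values of $w$ have order dividing $n$ (see \cite{S4} and the correction in \cite{KS1}). We remove these restrictions. A group is \emph{locally graded} if each of its nontrivial finitely generated subgroups has a nontrivial finite quotient.

\begin{thmB}
Let $w$ be a multilinear commutator and $n$ a positive integer. If a locally graded group $G$, for example a residually finite group, satisfies the law $w^n=1$, then $w(G)$ is locally finite.
\end{thmB}

Some finiteness condition is needed, since the law $[x,y]^n=1$ alone does not force $G'$ to be periodic \cite{DK}. The next theorem is the verbal form of the restricted Burnside problem. Its prime power case was studied in \cite{S3}.

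\begin{thmC}
Let $w$ be a multilinear commutator and $n$ a positive integer. The groups $G$ that satisfy $w^n=1$ and have $w(G)$ locally finite form a variety. In these groups the order of a subgroup generated by $d$ values of $w$ is bounded in terms of $w$, $n$ and $d$.
\end{thmC}

The main difficulty in Theorem A is to control the Fitting height when no law is available. We do this with a covering theorem that holds for all words. For a finite group $G$, let $D_0(G)=G$, and let $D_{i+1}(G)$ be the last term of the lower central series of $D_i(G)$.

\begin{thmD}
Let $u$ be a nontrivial word in $k$ variables and let $\varepsilon>0$. There is an integer $s$ with the following property. If $H$ is a subgroup of a finite soluble group $G$ and $u(\g)\in H$ for at least $\varepsilon|G|^k$ tuples $\g\in G^k$, then $D_s(G)\le H$.
\end{thmD}

Thus if $m$ subgroups cover the $u$-values of a finite soluble group, one of them contains $D_s(G)$ for some $s$ depending only on $u$ and $m$.

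The closest earlier work is that of Fumagalli, Leinen and Puglisi. They bound the nonsoluble length of a finite group in terms of its shortest law \cite{FLP1}, and in the preprint \cite{FLP2} they do the same for the Fitting height of a soluble group. The latter corresponds to the case $H=1$, $\varepsilon=1$ of Theorem D. That case would suffice for Theorems B and C, but our proof of Theorem A needs small $\varepsilon$. We do not use their results. Our proof does share with \cite{Ab,Bh,FLP1} the idea of arguing by induction on the length of the word and perturbing its arguments by elements of a normal subgroup.

\section{Finite groups with word values covered by few subgroups}

All groups in this section are finite, and all except those in Lemma \ref{nonsoluble} are soluble. Groups act on the right. The Fitting height $h(G)$ is the least $i$ with $D_i(G)=1$. The operators $D_i$ preserve inclusions and commute with taking quotients, and $D_i(D_j(G))=D_{i+j}(G)$.

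Two lemmas on linear groups come first. The argument for the first is standard.

\begin{lemma}
\label{smallrank}
For every $R$ there is $b$ with the following property. If a soluble linear group $X$ over a finite field is generated by elements $y$ such that $y-1$ has rank less than $R$, then $D_b(X)=1$.
\end{lemma}

\begin{proof}
The elements acting trivially on all composition factors of the underlying module form a nilpotent normal subgroup. So we may assume that $X\ne1$ acts irreducibly on a space $U$. By Zassenhaus' bound on the derived length of a soluble linear group, it suffices to show that $\dim U<4R$.

Suppose that $U$ is imprimitive. Write it as a direct sum of $m>1$ subspaces permuted primitively by $X$. A nontrivial element of a soluble primitive permutation group moves at least half of the points. Hence some generator $y$ moves at least $m/2$ summands, and $y-1$ has rank at least $(\dim U)/4$.

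Now let $U$ be primitive, and let $A$ be a maximal abelian normal subgroup of $X$. By Clifford's theorem, $a-1$ is invertible whenever $1\ne a\in A$. Put $C=C_X(A)$ and let $F$ be the Fitting subgroup of $C$. Then $C_C(F)=Z(F)=A$. If $F$ had class $c\ge3$, then $A\gamma_{c-1}(F)$ would be an abelian normal subgroup larger than $A$. Thus $F'\le A$.

Let $y\in X\setminus A$. If $y\notin C$, then $1\ne[y,a]\in A$ for some $a\in A$. If $y\in C$, then $[y,f]\ne1$ for some $f\in F$, and either $[y,f]\in A$ or $1\ne[y,f,f']\in A$ for some $f'\in F$. The rank of $[y,z]-1$ is at most twice that of $y-1$. Therefore $y-1$ has rank at least $(\dim U)/4$ for every $y\ne1$.
\end{proof}

The next proof follows the elimination in Dedekind's lemma on the independence of automorphisms. Let $E\le GL(V)$ be a finite group whose commutators are scalars of order dividing a prime $q$. Commutation makes $W=E/Z(E)$ a nondegenerate symplectic space over $\F_q$.

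\begin{lemma}
\label{dedekind}
In this situation, let $u_1=1,u_2,\dots,u_n\in GL(V)$ normalize $E$, and assume that $u_j-1$ has rank at least $2n^2$ on $W$ for all $j\ge2$. Let $\theta=\sum c_iu_i$, where the $c_i$ are scalars and $c_1\ne0$. Then $\dim Y\theta\ge4^{-n}\dim Y$ for every $E$-submodule $Y$ of $V$.
\end{lemma}

\begin{proof}
We choose $e_2,\dots,e_n\in E$ in turn. Let $U_j$ be the subspace of $W$ spanned by the images of the elements $e_l^{u_lu_i^{-1}}$ with $2\le l\le j$ and $1\le i\le n$; thus $U_1=0$. Since $\dim U_{j-1}<n^2$, the space $U_{j-1}^\perp(1-u_j)$ is not contained in $U_{j-1}$. Take $e_j$ with image in $U_{j-1}^\perp$ such that the image of $d_j=e_j(e_j^{u_j})^{-1}$ is not in $U_{j-1}$.

Put $a_{i1}=1$ and $a_{ij}=a_{i,j-1}(e_j-e_j^{u_ju_i^{-1}})$, and let $\theta_j=\sum_ic_ia_{ij}u_i$. Then $\theta_1=\theta$. As $e_j$ commutes with each $a_{i,j-1}$, we have
\[
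\theta_j=e_j\theta_{j-1}-\theta_{j-1}e_j^{u_j}.
\]
Hence $\dim Y\theta_j\le2\dim Y\theta_{j-1}$. For $i\ge2$ we have $a_{ii}=0$, and so $\theta_n=c_1a_{1n}$.

It remains to show that the spaces $Y_j=Ya_{1j}$ satisfy $\dim Y_j\ge\frac12\dim Y_{j-1}$. The kernel of $e_j-e_j^{u_j}$ on $Y_{j-1}$ consists of the vectors fixed by $d_j$. There is $f\in E$ with image in $U_{j-1}^\perp$ such that $fd_j=\xi d_jf$ for a scalar $\xi\ne1$. This $f$ commutes with $a_{1,j-1}$, so it preserves $Y_{j-1}$, and it maps the kernel into the $\xi$-eigenspace of $d_j$. The kernel therefore has at most half the dimension of $Y_{j-1}$.
\end{proof}

From now on $\g$ is a uniformly distributed element of $G^k$. For a word $u$ and a subgroup $H$ of $G$, let $P_u(G,H)$ be the probability that $u(\g)\in H$. This number does not change if $H$ is replaced by a conjugate. It is therefore the expected proportion of cosets of $H$ fixed by $u(\g)$, and so it does not change if $u$ is inverted or conjugated. It is also unaffected by factoring out a normal subgroup contained in $H$.

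Call $u$ \emph{scattered} if for every $\varepsilon>0$ there is $s$ such that $P_u(G,H)<\varepsilon$ whenever $D_s(G)\not\le H$. Theorem D says that all nontrivial words are scattered. Call $u$ \emph{weakly scattered} if for every $\varepsilon>0$ there is $s$ such that $P_u(G,H)<\varepsilon$ whenever $G$ has a normal subgroup $K$ with $H\cap K\trianglelefteq K$ and $D_s(K)\not\le H$. Scattered words are weakly scattered.

\begin{lemma}
\label{rank}
Let $u$ be weakly scattered, and let $R$ and $\varepsilon$ be positive. There is $s$ with the following property. Let $W$ be a finite $G$-module over a finite field, let $K\trianglelefteq G$, and let $Z$ be a $K$-submodule of $W$ on which $D_s(K)$ acts nontrivially. Then the probability that $u(\g)$ preserves $Z$ and $u(\g)-1$ has rank less than $R$ on $Z$ is smaller than $\varepsilon$.
\end{lemma}

\begin{proof}
Let $s_0$ be given by the definition of weakly scattered, let $b$ be as in Lemma \ref{smallrank}, and put $s=s_0+b$. Let $H$ be generated by all $y\in G$ such that $y$ preserves $Z$ and $y-1$ has rank less than $R$ on $Z$. Then $K$ normalizes $H$, and $D_b(H)$ acts trivially on $Z$. It follows that $D_{s_0}(K)\not\le H$, whence $P_u(G,H)<\varepsilon$.
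\end{proof}

We can now estimate the rank of a linear combination of word values.

\begin{lemma}
\label{combination}
Let $v_1,\dots,v_r$ be words such that $u_j=v_jv_1^{-1}$ is scattered for all $j\ge2$. Let $\theta=\sum\pm v_j$, with any fixed signs, and put $c=4^{-r-1}/r$. For every $\varepsilon>0$ there is $s$ with the following property. Let $p$ be a prime, $V$ an irreducible $\F_pG$-module, and $L$ a normal subgroup of $G$ such that $D_s(L)$ acts nontrivially on $V$. Then for each $L$-submodule $Z$ of $V$ we have
\[
\dim Z\theta(\g)\ge c\dim Z
\]
with probability at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
Take $m$ large enough to serve for each $u_j$, with $\varepsilon/(2r)$ in place of $\varepsilon$, both in the definition of scattered and in Lemma \ref{rank} with $R=2r^2$. Put $s=2m+1$. We may assume that $G$ acts faithfully on $V$. Let $C=D_m(L)$ and $B=D_{2m}(L)$, so that $B$ is not nilpotent.

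Choose $E$ minimal among the nontrivial nilpotent normal subgroups of $G$ with $E=[E,B]$. Such subgroups exist: the last nontrivial $D_i(B)$ is one. Then $E\le D_1(B)$, and $E$ is a $q$-group for a prime $q\ne p$. If $E_0<E$ is normal in $G$, then by minimality $[E_0,B,\dots,B]$ is eventually trivial. So $E_0$ lies in the hypercentre of $B$, which is centralized by $D_1(B)$. Hence $E_0$ lies in $A=Z(E)$.

Extend scalars to the algebraic closure of $\F_p$, keeping the notation $V$ and $Z$. It remains true that a nontrivial normal subgroup of $G$ fixes no nonzero vector. Write $V=\bigoplus V_\zeta$, where $\zeta$ ranges over the characters of $A$ occurring in $V$. Then $Z=\bigoplus Z_\zeta$, and each $Z_\zeta=Z\cap V_\zeta$ is an $E$-submodule. We define what it means for $\zeta$ to be \emph{bad} for $\g$, distinguishing two cases.

Suppose first that $[A,C]\ne1$. Call $\zeta$ bad if some $u_j(\g)$, $j\ge2$, fixes $\zeta$. The group $C$ does not fix $\zeta$, since otherwise $[A,C]$ would act trivially on $V_\zeta$. As $C\le D_m(G)$, the choice of $m$ shows that $\zeta$ is bad with probability at most $\varepsilon/2$.

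Suppose next that $[A,C]=1$. Then $E\ne A$, so $W=E/A$ is a chief factor of $G$, and $W=[W,B]$. Since $E'\ne1$, the alternating form $\zeta([a,b])$ on $W$ is nonzero. Let $W_\zeta$ be the quotient of $W$ by the radical of this form. The stabilizer of $\zeta$ in $G$ contains $C$ and acts on $W_\zeta$, and $D_m(C)=B$ acts nontrivially on $W_\zeta$. Call $\zeta$ bad if, for some $j\ge2$, the element $u_j(\g)$ fixes $\zeta$ and $u_j(\g)-1$ has rank less than $2r^2$ on $W_\zeta$. Apply Lemma \ref{rank} to the $C$-submodule $W_\zeta^*$ of the dual module $W^*$. Again $\zeta$ is bad with probability at most $\varepsilon/2$.

By Markov's inequality, with probability at least $1-\varepsilon$ the spaces $Z_\zeta$ with $\zeta$ not bad account for at least half of $\dim Z$. Fix such a $\g$, and write $u_j$ for $u_j(\g)$. Join $\zeta$ to $\zeta u_j$ whenever these characters differ. The resulting graph has degree at most $2r-2$, so it can be coloured with fewer than $2r$ colours. Hence there is a set $I$ of pairwise nonadjacent characters, none of them bad, with
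\[
\sum_{\zeta\in I}\dim Z_\zeta\ge\frac{\dim Z}{4r}.
\]

Restrict $\theta(\g)v_1(\g)^{-1}=\pm1+\sum_{j\ge2}\pm u_j$ to $\bigoplus_{\zeta\in I}Z_\zeta$, and then project onto $\bigoplus_{\zeta\in I}V_\zeta$. This map is block diagonal. Its block at $\zeta$ is $\pm1+\sum\pm u_j$, the sum being over those $j\ge2$ for which $u_j$ fixes $\zeta$. In the first case the block is $\pm1$. In the second case it has rank at least $4^{-r}\dim Z_\zeta$, by Lemma \ref{dedekind} applied to the image of $E$ in $GL(V_\zeta)$. Summing over $I$ gives the result.
\end{proof}

\begin{lemma}
\label{step}
Let $u$ be a cyclically reduced word of length $n\ge1$, and assume that all nontrivial words of smaller length are scattered. There is $\eta\in(0,1)$ with the following property. For every $\delta>0$ there is $s$ such that
\[
P_u(G,H)\le(1-\eta)P_u(G,HL)+\delta
\]
whenever $L\trianglelefteq G$ and $D_s(L)\not\le H$.
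\end{lemma}

\begin{proof}
Write $u=y_1\cdots y_n$ as a product of letters, and assume that the variable $x_1$ occurs in $u$. Consider the Fox derivative
\[
\theta=\sum_{y_j=x_1}y_{j+1}\cdots y_n-\sum_{y_j=x_1^{-1}}y_j\cdots y_n=\sum_{i=1}^r\pm v_i,
\]
and put $\theta^*=\sum\pm v_i^{-1}$. Since $u$ is cyclically reduced, the $v_i$ are distinct terminal segments of $u$, and they do not include both $1$ and $u$. So for $i\ge2$ the word $v_i^{-1}v_1$ is conjugate to a nontrivial word of length less than $n$. Thus Lemma \ref{combination} applies to $\theta^*$. Let $c$ and $s_0$ be the numbers it provides for $\varepsilon=\delta$, and put $\eta=c/2$ and $s=s_0+1$.

We may assume that $H$ contains no nontrivial normal subgroup of $G$. Let $N=D_l(L)$ be the last nontrivial term of the series of $L$, so that $l\ge s$, and put $M=D_{l-1}(L)$. Let $S$ be a nontrivial Sylow $p$-subgroup of the nilpotent group $N$, and let $V=S/\Phi(S)$. Then $N$ acts trivially on $V$, and $V=[V,M]$. Let $Q/N$ be the Hall $p'$-subgroup of the nilpotent group $M/N$. Since $M/Q$ is a $p$-group, $V=[V,Q]$. By Maschke's theorem $Q$, and hence $D_{s_0}(L)$, acts nontrivially on every $G$-composition factor of $V$ and of its dual $V^*$.

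As $H\cap S\ne S$, some nonzero $\chi\in V^*$ vanishes on the image of $H\cap S$. For $x\in L$, the functional $\chi x$ vanishes on the image of $H^x\cap S$. Let $Z$ be the span of $\chi L$, and put
\[
\rho(\g)=\frac{\dim Z\theta^*(\g)}{\dim Z}.
\]
Choose a basis of $Z$ inside $\chi L$. Each of its translates by $L$ is again a basis, and so contains at least $\dim Z\theta^*(\g)$ vectors not annihilated by $\theta^*(\g)$. Averaging over the translates, we find that $\chi x\,\theta^*(\g)\ne0$ for at least $\rho(\g)|L|$ elements $x\in L$.

For $z\in S$, let $\g_z$ be obtained from $\g$ by replacing $g_1$ with $g_1z$. Then $u(\g)^{-1}u(\g_z)$ lies in $S$, and its image in $V$ is $\bar z\,\theta(\g)$, where $\bar z=z\Phi(S)$. Suppose that $\chi x\,\theta^*(\g)\ne0$. Then $z\mapsto(\chi x)(\bar z\,\theta(\g))$ is a nontrivial homomorphism, and it is constant on the set of $z$ with $u(\g_z)\in H^x$. So this set contains at most half of $S$. It is empty unless $u(\g)\in HL$. Averaging over $\g$, $x$ and $z$, we obtain
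\begin{equation}
\label{average}
P_u(G,H)\le\frac1{|G|^k}\sum_{u(\g)\in HL}\Bigl(1-\frac{\rho(\g)}2\Bigr).
\end{equation}

Intersect $Z$ with a $G$-composition series of $V^*$. This gives $L$-submodules $Z_i$ of the composition factors with $\sum\dim Z_i=\dim Z$ and $\sum\dim Z_i\theta^*(\g)\le\dim Z\theta^*(\g)$. Let $\beta(\g)$ be the fraction of $\dim Z$ contributed by those $Z_i$ for which $\dim Z_i\theta^*(\g)<c\dim Z_i$. Then $\rho(\g)\ge c(1-\beta(\g))$, and by Lemma \ref{combination} the mean of $\beta$ is at most $\delta$. Substituting in (\ref{average}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem D]
We show that $u$ is scattered by induction on its length. We may assume that $u$ is cyclically reduced. Let $\eta$ be as in Lemma \ref{step}. Given $\varepsilon>0$, choose $T$ with $(1-\eta)^T<\varepsilon/2$, and let $s\ge1$ correspond to $\delta=\eta\varepsilon/2$. We claim the following.

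\smallskip
$(*)$ \emph{If $K\trianglelefteq G$ and $t\ge s$, and the subgroups $HD_{it}(K)$ with $0\le i\le2T$ are all distinct, then $P_u(G,H)<\varepsilon$.}
\smallskip

Indeed, put $L_i=D_{2it}(K)$ and $H_i=HL_i$. For $i<T$ we have $D_s(L_i)\not\le H_{i+1}$ and $H_{i+1}L_i=H_i$. Hence
\[
P_u(G,H_{i+1})\le(1-\eta)P_u(G,H_i)+\delta,
\]
and therefore $P_u(G,H)\le P_u(G,H_T)\le(1-\eta)^T+\delta/\eta<\varepsilon$.

Suppose that $K\trianglelefteq G$, that $H\cap K\trianglelefteq K$, and that $D_{2Ts}(K)\not\le H$. Then the subgroups $HD_i(K)\cap K=(H\cap K)D_i(K)$ are distinct for $0\le i\le2Ts$, so $(*)$ applies. Since $\varepsilon$ was arbitrary, $u$ is weakly scattered. In particular, Lemma \ref{rank} is available for $u$.

Choose $R$ with $2^{-R}<\varepsilon/2$. Take $t\ge s$ so large that $t-1$ serves in Lemma \ref{rank} for $u$, $R$ and $\varepsilon/2$. We will prove that $P_u(G,H)<\varepsilon$ for every subgroup $H$ with $D_{2Tt}(G)\not\le H$.

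By $(*)$ with $K=G$, we may assume that for some $i<2T$ the subgroup $C=D_{it}(G)$ satisfies $HC=HD_t(C)$. Note that $HC\ne H$. Let $N\le D_t(C)$ be normal in $G$ and minimal subject to $HN=HC$, and let $N/N_0$ be a chief factor of $G$. Then $HN_0\ne HN$. Replace $H$ by $HN_0$, which can only increase the probability, and factor out $N_0$. Now $N$ is an elementary abelian normal subgroup with
\[
N\not\le H,\qquad N\le D_t(C),\qquad C\le HN.
\]

The group $HN$ acts on the set $\Delta$ of cosets of $H$ in $HN$ by affine transformations of the space $U=N/(H\cap N)$. The linear part of this action is conjugation. If $D_{t-1}(C)$ centralized $U$, it would act on $\Delta$ by translations, and then $N\le D_t(C)$ would act trivially on $\Delta$. This is not the case. So $D_{t-1}(C)$ acts nontrivially on the $C$-submodule $U^*$ of $N^*$. By Lemma \ref{rank}, the probability that $u(\g)\in HN$ and $u(\g)-1$ has rank less than $R$ on $U$ is smaller than $\varepsilon/2$.

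An affine transformation whose linear part $y$ has $y-1$ of rank at least $R$ fixes at most $2^{-R}|\Delta|$ points. The stabilizers of the points of $\Delta$ are conjugates of $H$. Averaging over $\Delta$, we conclude that $P_u(G,H)<\varepsilon/2+2^{-R}<\varepsilon$.
\end{proof}

To pass to nonsoluble groups we need one more lemma. A finite group is \emph{semisimple} if it is a direct product of nonabelian simple groups. The \emph{nonsoluble length} $\lambda(G)$ is the least number of nonsoluble factors in a normal series whose factors are soluble or semisimple. For $N\trianglelefteq G$ we have $\lambda(N)\le\lambda(G)\le\lambda(N)+\lambda(G/N)$. Khukhro and Shumyatsky \cite{KS1} proved that $G$ has a soluble subgroup of Fitting height at least $\lambda(G)$. We adapt their argument so that this subgroup covers the soluble quotients of $G$.

\begin{lemma}
\label{nonsoluble}
Every finite group $G$ has a soluble subgroup $R$ such that $h(R)\ge\lambda(G)$ and $RK=G$ for every $K\trianglelefteq G$ with $G/K$ soluble.
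\end{lemma}

\begin{proof}
We use induction on $|G|$, and may assume that $G\ne1$ has trivial soluble radical. Let $S=S_1\times\dots\times S_m$ be the socle, and let $J$ be the kernel of the action of $G$ on the simple factors $S_i$. By the Schreier conjecture $J/S$ is soluble. Let $R_1/J$ be the subgroup of $G/J$ given by induction, and put $h=h(R_1/J)$. Then $h\ge\lambda(G)-1$.

If $h\ge1$, let $q$ be a prime dividing the order of $D_{h-1}(R_1/J)$; otherwise let $q$ be any prime. For each $i$, choose a prime $p_i\ne q$ dividing $|S_i|$ and depending only on the isomorphism type of $S_i$. Let $Y_i$ be a Sylow $p_i$-subgroup of $S_i$, and put $Y=\prod Y_i$. The Frattini argument gives $R_1=SN_{R_1}(Y)$. Take $R_0\le N_{R_1}(Y)$ minimal subject to $R_1=SR_0$. Then $R_0\cap S\le\Phi(R_0)$, so $R=R_0Y$ is soluble. If $G/K$ is soluble, then $S\le K$, and hence $RK=R_1K=G$.

It remains to check that $h(R)>h$. This is clear if $h=0$. Suppose that $h\ge1$ and $h(R)\le h$. Then $D_{h-1}(R)$ is nilpotent, and its Sylow $q$-subgroup $Q$ is not contained in $J$. But $Q$ and $Y$ are normal subgroups of $R$ of coprime orders. So $Q$ centralizes every $Y_i$ and therefore normalizes every $S_i$, a contradiction.
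\end{proof}

\section{Proofs of the main results}

We begin with a structure theorem that is valid for every nontrivial word.

\begin{thm}
\label{structure}
Let $u$ be a nontrivial word, and let $G$ be a profinite group in which the $u$-values of infinite order are covered by countably many procyclic subgroups. Then $G$ has a finite series of closed normal subgroups in which each factor is pronilpotent or an inverse limit of finite semisimple groups.
\end{thm}

\begin{proof}
The hypothesis passes to closed subgroups and continuous quotients. Suppose first that $G$ is prosoluble, and let $C_1,C_2,\dots$ be the procyclic subgroups. The space $G^k$ is the union of the countably many closed sets
\[
\{\g:u(\g)^n=1\}\qquad\text{and}\qquad\{\g:u(\g)\in C_i\}.
\]
One of them has Haar measure $\varepsilon>0$. Apply Theorem D, to $u^n$ or to $u$, in the finite continuous quotients $\bar G$ of $G$. We obtain a single $s$ such that every $D_s(\bar G)$ is cyclic. So $G$ has a finite series of closed characteristic subgroups with pronilpotent factors.

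In the general case we claim that $\lambda(G/N)$ is bounded as $N$ ranges over the open normal subgroups. Assume not. We construct descending chains of open subgroups $H_i$ and open normal subgroups $N_i\le H_i$ of $G$ such that $H_i/N_i$ is soluble of Fitting height at least $i$ and $H_{i+1}N_i=H_i$. Start with $H_0=N_0=G$. Given $H_i$ and $N_i$, choose an open normal subgroup $N_{i+1}\le N_i$ with $\lambda(N_i/N_{i+1})>i$. Then take for $H_{i+1}/N_{i+1}$ the subgroup of $H_i/N_{i+1}$ provided by Lemma \ref{nonsoluble}.

By compactness, $H=\bigcap H_i$ satisfies $HN_i=H_i$ for all $i$. Hence $H/\bigcap N_i$ is a prosoluble group whose finite quotients have unbounded Fitting height. This contradicts the first paragraph and proves the claim.

Consequently there is $l$ such that every $G/N$ has a normal series of length $l$ whose factors are alternately soluble and semisimple, trivial factors being allowed. The sets of all such series form an inverse system of nonempty finite sets. An element of its limit gives a series of closed normal subgroups of $G$ whose factors are prosoluble or inverse limits of semisimple groups. The prosoluble factors can be refined by the first paragraph.
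\end{proof}

For the rest of the paper $w$ is a multilinear commutator in $k$ variables. Every $\delta_k$-value is a $w$-value \cite[Lemma 4.1]{S2}, so $G^{(k)}\le w(G)$. Every $\delta_{j+1}$-value is a $\delta_j$-value, and hence the set of $\delta_k$-values is closed under taking commutators. Derived subgroups are understood in the abstract sense. We freely use Schmidt's theorem that an extension of a locally finite group by a locally finite group is locally finite.

\begin{lemma}
\label{series}
Let $G$ be a group with a finite normal series in which each factor is abelian or locally finite. If all $w$-values in $G$ have finite order, then $w(G)$ is locally finite.
\end{lemma}

\begin{proof}
We first show, by induction on the length of the series, that $G^{(k)}$ is locally finite. Let $A$ be the lowest nontrivial term, so that $G^{(k)}A/A$ is locally finite. We may assume that $A$ is abelian and, after factoring out its torsion subgroup, that it is torsion-free.

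Let $H$ be generated by a finite set $X$ of $\delta_k$-values. For $a\in A$ and $x_1,\dots,x_k\in X$, the element $[a,x_1,\dots,x_j]$ is a $\delta_j$-value for each $j\le k$. So $[a,x_1,\dots,x_k]$ is an element of finite order in $A$, and is therefore trivial. The products $(x_1-1)\cdots(x_k-1)$ generate the $k$th power of the augmentation ideal of $\mathbb ZH$ as a right ideal. It follows that $H\cap A\le Z_k(H)$. Since $H\cap A$ has finite index in $H$, Baer's theorem \cite[14.5.1]{Rob} shows that $\gamma_{k+1}(H)$ is finite. The nilpotent group $H/\gamma_{k+1}(H)$ is generated by finitely many elements of finite order. Hence $H$ is finite, and $G^{(k)}$ is locally finite.

We may now assume that $G$ is soluble. By \cite[Theorem B]{FM}, in a soluble group $w(G)$ has a finite normal series whose factors are abelian and generated by images of $w$-values. These factors are periodic, and the lemma follows.
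\end{proof}

The pronilpotent factors are handled by a known Lie-theoretic argument, of the kind used in \cite{S1,S2}. We include it for completeness.

\begin{lemma}
\label{pronilpotent}
Let $G$ be a pronilpotent group in which all $\delta_k$-values have finite order. Then $G^{(k)}$ is locally finite.
\end{lemma}

\begin{proof}
Finitely many elements of finite order lie in the product of finitely many Sylow subgroups. So we may assume that $G$ is a pro-$p$ group. Let $H$ be the closed subgroup generated by $\delta_k$-values $a_1,\dots,a_d$. We must show that $H$ is finite.

Let $\mathcal L$ be the graded restricted Lie algebra over $\F_p$ associated with the Zassenhaus series of $H$ (see \cite[Chapter 12]{DDMS}). Its bracket and $p$-map are induced by commutators and $p$th powers in $H$. It is generated, as a restricted algebra, by the images $\tilde a_i$ of the $a_i$ in degree one. Let $L$ be the ordinary Lie subalgebra generated by the $\tilde a_i$. Every group commutator in the $a_i$ is a $\delta_k$-value, and so has finite order. Hence every Lie commutator in the $\tilde a_i$ is annihilated by an iterate of the $p$-map. In particular it is ad-nilpotent.

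By Baire's theorem, some law $\delta_k^n=1$ holds on a product of cosets of an open subgroup of $H$. By a theorem of Wilson and Zelmanov \cite[Theorem 1]{WZ}, such a coset identity implies that $L$ satisfies a polynomial identity. Zelmanov \cite[Theorem 1.1]{Z2} proved that a finitely generated Lie algebra with a polynomial identity is nilpotent if all commutators in its generators are ad-nilpotent. Thus $L$ has a finite basis consisting of commutators in the $\tilde a_i$. By Jacobson's formula, $\mathcal L$ is spanned by the images of this basis under the iterates of the $p$-map. So $\mathcal L$ is finite-dimensional, and $H$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem A]
The identity component $G^0$ is abelian. Otherwise it would have a nonabelian compact connected Lie group as a quotient. Such a group contains a nonabelian free subgroup, and hence a $w$-value of infinite order.

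Apply Theorem \ref{structure} to the profinite group $G/G^0$, and let $N$ be a factor of the resulting series. If $N$ is pronilpotent, then $N^{(k)}$ is locally finite by Lemma \ref{pronilpotent}, and $N/N^{(k)}$ is soluble. Suppose that $N$ is an inverse limit of semisimple groups. Every element of a finite nonabelian simple group is a commutator \cite{LOST}, so by compactness every element of $N$ is a $\delta_k$-value. Thus $N$ is a periodic profinite group, and it is locally finite by \cite{W,Z1}.

Therefore $G$, as an abstract group, has a finite normal series whose factors are abelian or locally finite. The result follows from Lemma \ref{series}.
\end{proof}

\begin{proof}[Proof of Theorem B]
If $G$ is residually finite, apply Theorem A to its profinite completion, which also satisfies the law $w^n=1$.

Let $G$ be locally graded. By Lemma \ref{series} it suffices to prove that every subgroup $H$ generated by finitely many $\delta_k$-values is finite. The $\delta_k$-values of $G$ that lie in $H$ form a normal generating subset of $H$, so their commutators generate $H'$. Repeating this argument, we see that each $H^{(i)}$ is generated by $\delta_k$-values of $G$. Hence each $H^{(i)}/H^{(i+1)}$ is periodic, and $H/H^{(k)}$ is locally finite.

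Let $R$ be the intersection of all subgroups of finite index in $H$. By the residually finite case, applied to the word $\delta_k$, the group $(H/R)^{(k)}$ is locally finite. Hence $H/R$ is finite. Then $R$ is finitely generated and has no nontrivial finite quotient, so $R=1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The class in question is closed under taking subgroups and quotients. Each of its members is an extension of a locally finite group by a soluble group, and so is locally graded. A Cartesian product of members of the class is therefore locally graded and satisfies $w^n=1$. By Theorem B it belongs to the class, which is thus a variety by Birkhoff's theorem.

In the free group of countable rank of this variety, evaluate $w$ on $d$ disjoint sets of free generators. These $d$ values generate a finite subgroup, and every subgroup generated by $d$ values of $w$ in a group of the variety is a homomorphic image of it.
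\end{proof}

\end{document}
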